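\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the List-Decoding Capacity of Quantum Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $p\le 2/11$, we prove that the capacity of qubit codes for list decoding from a fraction $p$ of worst-case errors is exactly the hashing bound $1-H(p)-p\log_2 3$. At rate $\eps$ below this bound, a random stabilizer code has list size $O(1/\eps)$. At rate $\eps$ above it, every quantum code has exponentially large list size, even if it is degenerate or non-additive. The range of $p$ covers all rates from $0.028$ to $1$.

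We also prove that for depolarizing noise of strength $p\le 1/10$, no stabilizer code beats the hashing bound. Stabilizer codes have been known to beat it near $p=0.19$ since the work of Shor and Smolin.

The obstacle to both converses is degeneracy: many errors may act in the same way on the code. The main step is to show that the stabilizers that merge errors also make the syndromes unevenly loaded, and that the second effect outweighs the first.
\end{abstract}

\newpage

\section{Introduction}

How much redundancy does a code need in order to withstand a given fraction of errors? For a classical linear code, the basic limit comes from counting syndromes. A code of rate $R$ in $\F_q^n$ has $q^{(1-R)n}$ syndromes, and there are about $q^{H_q(p)n}$ errors of weight at most $pn$, where
\[ H_q(x)=x\log_q(q-1)-x\log_qx-(1-x)\log_q(1-x). \]
If $R>1-H_q(p)$, some syndrome is shared by exponentially many of these errors, and no decoder can narrow the possibilities to a short list. Below this rate short lists are possible~\cite{ZP81,Elias91}. Thus $1-H_q(p)$ is the capacity for list decoding.

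The quantum counterparts of linear codes are stabilizer codes~\cite{Got97,CRSS98}. An error on $n$ qubits is described by a word over a four-letter alphabet, and a code of rate $R$ has $2^{(1-R)n}$ syndromes. The same count therefore suggests the limit
\[ 1-2H_4(p)=1-H(p)-p\log_23 , \]
which is called the \emph{hashing bound}. (Here $H=H_2$.) But the count no longer proves anything. Two errors that differ by a stabilizer have the same effect on the code, so a syndrome with exponentially many errors may leave the decoder in no doubt about what to do. This phenomenon is called \emph{degeneracy}.

\medskip\noindent{\bf List decoding of quantum codes.}
Let $\Sigma=\F_2^2$. For $x\in\Sigma^n$, let $|x|$ be its Hamming weight and $P_x$ the corresponding Hermitian Pauli operator. The product $P_xP_y$ equals $P_{x+y}$ up to a phase, and $P_xP_y=(-1)^{[x,y]}P_yP_x$, where $[\cdot,\cdot]$ is the symplectic form. Write $B_n(p)=\{x\in\Sigma^n:|x|\le pn\}$.

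A stabilizer code with $k$ logical qubits is given by an $\F_2$-subspace $S\subseteq S^\perp$ of dimension $n-k$. The code is a joint eigenspace of the operators $P_s$, $s\in S$, and its rate is $k/n$. The \emph{syndrome} of an error $x$ is the coset $x+S^\perp$, and its \emph{class} is the coset $x+S$. The decoder sees the syndrome and needs the class. The \emph{list size} at radius $p$ is the largest number of classes that meet $B_n(p)$ and have a common syndrome~\cite{LS08,BGG24}.

We want a converse that also applies to codes with no stabilizer structure. A general quantum code is a subspace $\C\subseteq(\mathbb C^2)^{\otimes n}$, and its rate is $(\log_2\dim\C)/n$. We use the following relaxation of the Knill--Laflamme conditions~\cite{KL97}.

\begin{definition}[List-decodability]\label{def:ld}
Let $\C$ be a quantum code of dimension $M$ with projector $\Pi$, and put $g(x,y)=\tr(\Pi P_x^\dagger P_y)/M$. The code is $(p,L)$-list-decodable if for every family of vectors $\psi_x\in\C$ indexed by $x\in B_n(p)$,
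\[ \Bigl\|\sum_xP_x\psi_x\Bigr\|^2\le L\sum_{x,y}g(x,y)\,\langle\psi_x,\psi_y\rangle . \]
\end{definition}

For a stabilizer code, the least such $L$ is exactly the list size (Claim~\ref{clm:stab}). For $L=1$ the two sides are quadratic forms of equal trace, so they must coincide, and this is the Knill--Laflamme condition for exact correction. The \emph{list-decoding capacity} at radius $p$ is the supremum of the rates of families of $(p,L)$-list-decodable codes with $L$ bounded.

\medskip\noindent{\bf Context of this work.}
Guruswami, H{\aa}stad and Kopparty~\cite{GHK} showed that a random linear code at distance $\eps$ from capacity has list size $O(1/\eps)$. The leading constant is now known over every field~\cite{LW18,YZ26,Sil26}. Their theorem says that, up to a constant in the list size, a random linear code does as well as any code we know how to produce, at rates up to the best possible one.

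For quantum codes, the prior question of what the best possible rate is had no answer. There is good reason to doubt the naive one. Shor and Smolin~\cite{SS96,DSS98} found degenerate stabilizer codes that beat the hashing bound for \emph{random} errors. Their codes, and later improvements~\cite{SS07,FW08}, work at noise levels close to $p\approx0.1893$, where the hashing bound vanishes. It has been a long-standing question whether degeneracy also helps at lower noise.

\medskip\noindent{\bf Status of the capacity question.}
Leung and Smith~\cite{LS08} introduced quantum list codes. They showed that random stabilizer codes approach the hashing bound, with lists generated by $O(1/\eps)$ errors and hence of size $2^{O(1/\eps)}$. Over large alphabets, quantum list decoding near the Singleton bound is studied in~\cite{BGG24,JM26}.

In the other direction one can use upper bounds on the quantum capacity of the depolarizing channel. For small $p$ these come within $O(p^2\log(1/p))$ of the hashing bound~\cite{LLS18}. We know of no earlier matching converse at any $p>0$ where the hashing bound is positive, either for list decoding or for stabilizer codes under depolarizing noise.

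The closest earlier result concerns exact correction, the case $L=1$. Ashikhmin and Litsyn~\cite{AL99} proved by linear programming that degenerate codes obey the asymptotic Hamming bound for relative distances up to about $1/3$. No code is known to reach that bound in their setting.

\medskip\noindent{\bf Our contribution.}
We prove that the list-decoding capacity of quantum codes equals the hashing bound for all $p\le2/11$, and that random stabilizer codes approach it with list size $O(1/\eps)$. As a consequence, the Elias--Bassalygo bound holds for degenerate stabilizer codes. By a different argument, we prove that the hashing bound is also the exact capacity of stabilizer codes on the depolarizing channel for all $p\le1/10$.

These results have limits. For $p>2/11$ we obtain only that the list-decoding capacity is below $0.028$. The theorem on random errors is for stabilizer codes, and does not determine the unrestricted quantum capacity. We also do not narrow the gap, pointed out in~\cite{GHK}, between the lower and upper bounds on the list size of classical codes.

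Here is the idea behind the converse. The classical count uses an average syndrome. In a degenerate code an average syndrome may carry too few classes, so we look at the heavily loaded ones. Put
\begin{equation}\label{eq:rhozeta}
\rho=1-\frac{4p}3,\qquad \zeta=2\sqrt{\frac{p(1-p)}3}+\frac{2p}3 .
\end{equation}
A stabilizer of small weight $w$ has two effects. It maps about a fraction $\zeta^w$ of the errors of weight $pn$ to other such errors, which helps the code. It also gives one bit of the syndrome a bias of about $\rho^w$, which adds $\rho^{2w}$ to the normalized second moment of the load. When $\zeta\le\rho^2$, the second effect is the larger. The proof extends this comparison to stabilizers of every weight.

\section{Results and Methods}

Our main result determines the capacity.

\begin{theorem}\label{thm:main}
Let $p\in(0,2/11]$ and $R^*=1-2H_4(p)$. There is a constant $C_p$ such that the following hold for every $\eps\in(0,R^*)$ and all large enough $n$.
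\begin{enumerate}
\item[(a)] A random stabilizer code with $\lfloor(R^*-\eps)n\rfloor$ logical qubits is $(p,C_p/\eps)$-list-decodable with probability at least $1-2^{-n}$.
\item[(b)] Every $(p,L)$-list-decodable quantum code of rate at least $R^*+\eps$ has $L\ge2^{\eps n}/n^5$.
\end{enumerate}
\end{theorem}

Part (a) adapts the argument of~\cite{GHK} to the symplectic setting. The substance of the theorem is part (b). It follows from a Hamming bound with lists that holds at every block length. Let $V_j=\binom nj3^j$ be the number of words of weight $j$.

\begin{theorem}[Quantum Hamming bound with lists]\label{thm:hamming}
There is an absolute constant $C$ such that for all integers $0\le t\le2n/11$, every $(t/n,L)$-list-decodable code of dimension $M$ on $n$ qubits satisfies
\[ M\cdot V_t\le Cn^3\cdot L\cdot2^n . \]
\end{theorem}

The proof uses the second moment to reduce the theorem to a comparison of two explicit functions. For $u\in\Sigma^n$ of weight $w$, let
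\[ K_j(w)=\sum_{|x|=j}(-1)^{[x,u]},\qquad N_j(w)=\#\{(x,y):|x|=|y|=j,\ x+y=u\}. \]
The first is the Krawtchouk polynomial, and measures the bias that $u$ gives to the syndrome. The second measures how many errors $u$ merges. Define
\[ \Lambda_t(w)=\sum_{j=0}^t\frac{K_j(w)^2}{V_j},\qquad \Psi_t(w)=\sum_{j=0}^t\frac{N_j(w)}{V_j}. \]

\begin{lemma}[Bias dominates merging]\label{lem:compare}
There is an absolute constant $C$ such that for all $n\ge100$, $t\le2n/11$ and $0\le w\le n$,
\[ V_t\cdot\Psi_t(w)\le Cn^3\cdot\Lambda_t(w). \]
\end{lemma}

Ashikhmin and Litsyn~\cite{AL99} already compare $K_t(w)^2$ with $N_t(w)$ in their bound for exact correction. We add two things. The first is that such a comparison controls list size, even though a list-decodable code need not satisfy any of the Knill--Laflamme equations on which their program is based. The second is a complete analytic proof of the comparison. It sums over all radii $j\le t$ so as to pass the zeros of $K_t$, and it stops just short of the point $p\approx0.1838$ where $\zeta\le\rho^2$ ceases to hold.

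Theorem~\ref{thm:hamming} also gives a bound on minimum distance that is stronger than the asymptotic Hamming bound. The distance of a stabilizer code is the least weight in $S^\perp\setminus S$.

\begin{corollary}[Elias--Bassalygo bound for degenerate codes]\label{cor:elias}
Let $0<\delta\le116/363\approx0.3196$. Every stabilizer code of distance at least $\delta n$ has rate at most $1-2H_4(J)+o(1)$, where $J=\frac34\bigl(1-\sqrt{1-4\delta/3}\bigr)$.
\end{corollary}

We turn to random errors. Under depolarizing noise of strength $p$, the error $Z\in\Sigma^n$ has independent coordinates, each equal to $0$ with probability $1-p$ and to each other letter with probability $p/3$. We write $\mathbf H$ for Shannon entropy in bits.

\begin{theorem}\label{thm:random}
Let $p\in(0,1/10]$. Every stabilizer code with $k$ logical qubits satisfies
\begin{equation}\label{eq:entropy}
k-\mathbf H(Z+S\mid Z+S^\perp)\le(1-2H_4(p))\,n .
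\end{equation}
If its rate is at least $1-2H_4(p)+\eps$, then every decoder finds the class of $Z$ from its syndrome with probability at most $2\cdot2^{-c_p\eps^2n}$, where $c_p>0$ depends only on $p$.
\end{theorem}

The left side of~\eqref{eq:entropy} is the coherent information of the code. This is the quantity that the codes of~\cite{SS96,DSS98,SS07,FW08} push above the hashing bound. Random stabilizer codes achieve the hashing bound~\cite{BDSW96,Got97}, so Theorem~\ref{thm:random} determines the capacity of stabilizer codes in its range.

A second moment does not suffice here, since the channel cannot choose a heavy syndrome. We instead compare both effects of the stabilizers with erasures. For $T\subseteq[n]$, let $S_T$ consist of the words of $S$ supported inside $T$. Put
\[ f_S(e)=\E\log_2|S_T|, \]
where $T$ contains each coordinate independently with probability $e$. The function $f_S$ is nondecreasing.

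\begin{lemma}\label{lem:erasure}
Let $p\in(0,3/4)$ and let $S$ be any $\F_2$-subspace of $\Sigma^n$. With $\rho,\zeta$ as in~\eqref{eq:rhozeta}, put $e_1=\log_4(1+3\zeta)$ and $e_2=\rho+(1-\rho)\ln(1-\rho)$. Then
\[ \mathbf H(Z\mid Z+S)\le f_S(e_1)\qquad\text{and}\qquad \log_2|S|-\mathbf H(Z+S^\perp)\ge f_S(e_2). \]
\end{lemma}

The first inequality is a four-letter form of Samorodnitsky's bound on weight enumerators~\cite{Sam20,HSS21}. The second reverses the direction of the comparisons with erasures in~\cite{Sam16,PW17}. Both are proved, as in those works, by changing one coordinate at a time.

\subsection{Larger alphabets}

The arguments extend to systems of $n$ qudits of any prime power dimension $q$. The error alphabet is then $\F_q^2$, and the hashing bound is $1-2H_{q^2}(p)$, with rates measured in base $q$. We have not optimized the range of $p$.

\begin{theorem}\label{thm:qmain}
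For every prime power $q$, Theorem~\ref{thm:main} holds for qudits of dimension $q$ with $R^*=1-2H_{q^2}(p)$ and $p\in(0,1/8]$. There is also $p_q>0$ such that Theorem~\ref{thm:random} holds for $p\le p_q$, with $H_{q^2}$ in place of $H_4$ and entropies in base $q$. The constants may depend on $q$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first check that the two notions of list size agree.

\begin{claim}\label{clm:stab}
A stabilizer code of list size $L_0$ at radius $p$ is $(p,L)$-list-decodable if and only if $L\ge L_0$.
\end{claim}
\begin{proof}
Choose a representative $x_c\in B_n(p)$ for each class $c$ that meets the ball. For $x\in c$ there is a phase $\gamma_x$ with $P_x=\gamma_xP_{x_c}$ on $\C$. Put $\xi_c=\sum_{x\in c\cap B_n(p)}\gamma_x\psi_x$.

We have $g(x,y)=\bar\gamma_x\gamma_y$ if $x,y$ are in the same class, and $g(x,y)=0$ otherwise. So the right side in Definition~\ref{def:ld} is $L\sum_c\|\xi_c\|^2$. Errors with different syndromes map $\C$ to orthogonal spaces. So the left side is
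\[ \sum_{\text{syndromes }\sigma}\Bigl\|\sum_{c\subseteq\sigma}P_{x_c}\xi_c\Bigr\|^2\le L_0\sum_c\|\xi_c\|^2 . \]
For equality, take a syndrome $\sigma$ with $L_0$ classes and a unit vector $\eta$ in the corresponding image of $\C$. Set $\xi_c=P_{x_c}\eta$ for $c\subseteq\sigma$, and $\xi_c=0$ otherwise.
\end{proof}

For part (a) we use the main lemma of~\cite{GHK}, in the following form.

\begin{theorem}[Guruswami--H{\aa}stad--Kopparty]\label{thm:ghk}
Fix a prime power $Q$ and $p\in(0,1-1/Q)$. There is a constant $A$ with the following property, for each fixed $\ell$ and all large $n$. If $\ell$ vectors are drawn independently and uniformly from the ball of radius $pn$ about $0$ in $\F_Q^n$, then their span contains more than $A\ell$ points of that ball with probability at most $Q^{-5n}$.
\end{theorem}

We identify $\Sigma$ with the additive group of $\F_4$. An $\F_2$-span lies inside the $\F_4$-span, so the conclusion with $Q=4$ holds for $\F_2$-spans in $\Sigma^n$. By a random stabilizer code we mean one for which $S$ is uniform among the subspaces $S\subseteq S^\perp$ of dimension $n-k$.

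\begin{claim}\label{clm:witt}
If $v_1,\dots,v_m\in\Sigma^n$ are linearly independent and $m\le n$, then
\[ \Pr[v_1,\dots,v_m\in S^\perp]\le2^{m^2}2^{-m(n-k)} . \]
\end{claim}
\begin{proof}
Condition on $v_1,\dots,v_i\in S^\perp$. The conditional law of $S$ is invariant under all symplectic maps that fix $v_1,\dots,v_i$. By Witt's theorem, these maps can send $v_{i+1}$ to any vector outside the span of $v_1,\dots,v_i$ that has the same symplectic products with them. There are at least $4^n2^{-i}-2^i\ge4^n2^{-i-1}$ such vectors, and all are equally likely to lie in $S^\perp$. As $|S^\perp|=2^{n+k}$, the conditional probability that $v_{i+1}\in S^\perp$ is at most $2^{i+1}2^{-(n-k)}$. Multiply over $0\le i<m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Let $\ell_0=\lceil3/\eps\rceil+1\le5/\eps$ and $C_p=5A$. We show that with high probability no syndrome contains more than $A\ell_0$ points of $B_n(p)$. By Claim~\ref{clm:stab} this suffices.

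Suppose that some syndrome does, and let $\ell$ be the rank of its points in the ball. Choose $\min(\ell,\ell_0)$ linearly independent points $z_1,z_2,\dots$ among them. The differences $z_i-z_1$, $i\ge2$, are linearly independent and lie in $S^\perp$. Note that $|B_n(p)|\le2^{2H_4(p)n}\le2^n$ and $n-k\ge(2H_4(p)+\eps)n$. There are two cases.
\begin{itemize}
\item {\bf Case 1:} $\ell\ge\ell_0$. By Claim~\ref{clm:witt}, the expected number of such $\ell_0$-tuples is at most
\[ |B_n(p)|^{\ell_0}\,2^{\ell_0^2}\,2^{-(\ell_0-1)(n-k)}\le2^{\ell_0^2}\,2^{n-(\ell_0-1)\eps n}\le2^{\ell_0^2}\,2^{-2n}. \]
\item {\bf Case 2:} $\ell<\ell_0$. The span of $z_1,\dots,z_\ell$ then contains more than $A\ell$ points of the ball. By Theorem~\ref{thm:ghk}, at most a fraction $4^{-5n}$ of all $\ell$-tuples are like this. The expected number that have a common syndrome is therefore at most $2^{\ell^2}2^n4^{-5n}$.
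\end{itemize}
The sum of these bounds is less than $2^{-n}$ for large $n$.

(b) Apply Theorem~\ref{thm:hamming} with $t=\lfloor pn\rfloor$. Since $V_t=\Omega_p(2^{2H_4(p)n}/n)$ and $M\ge2^{(R^*+\eps)n}$, we get $L=\Omega_p(2^{\eps n}/n^4)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:hamming}}\label{sec:hamming}

In this section we deduce Theorem~\ref{thm:hamming} from Lemma~\ref{lem:compare}.

\medskip\noindent{\bf Theorem~\ref{thm:hamming} (restated)}\ \ {\it
There is an absolute constant $C$ such that for all integers $0\le t\le2n/11$, every $(t/n,L)$-list-decodable code of dimension $M$ on $n$ qubits satisfies $MV_t\le Cn^3L\,2^n$.}

\begin{proof}
We always have $L\ge1$, so by enlarging $C$ we may assume $n\ge100$. Following Shor and Laflamme~\cite{SL97}, define for $u\in\Sigma^n$
\[ a(u)=\frac{|\tr(\Pi P_u)|^2}{M^2},\qquad b(u)=\frac{\tr(\Pi P_u\Pi P_u^\dagger)}M . \]
For a stabilizer code these are the indicator functions of $S$ and $S^\perp$. In general $a\ge0$ and $a(0)=1$. Expanding $\Pi=2^{-n}\sum_u\tr(\Pi P_u)P_u$ gives the MacWilliams identity
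\begin{equation}\label{eq:macw}
b(s)=\frac M{2^n}\sum_ua(u)(-1)^{[s,u]} .
\end{equation}

\begin{claim}\label{clm:moment}
For every set $X$ of words of weight at most $t$,
\[ \sum_{x,y\in X}b(x+y)\le L\sum_{x,y\in X}a(x+y). \]
\end{claim}
\begin{proof}
Let $G$ be the operator on $\mathbb C^X\otimes\C$ whose $(x,y)$ block is $\Pi P_x^\dagger P_y\Pi$. Let $G'$ be the operator whose $(x,y)$ block is $g(x,y)\Pi$. Definition~\ref{def:ld} gives $0\preceq G\preceq LG'$. The product of two positive semidefinite operators has nonnegative trace, so $\tr(G^2)\le L\tr(GG')$. Finally,
\begin{align*}
\tr(G^2)&=\sum_{x,y}\tr(\Pi P_x^\dagger P_y\Pi P_y^\dagger P_x)=M\sum_{x,y}b(x+y),\\
\tr(GG')&=M\sum_{x,y}|g(x,y)|^2=M\sum_{x,y}a(x+y).\qedhere
\end{align*}
\end{proof}

Apply the claim with $X$ the set of words of weight $j\le t$. By~\eqref{eq:macw}, it becomes
\begin{equation}\label{eq:sphere}
\frac M{2^n}\sum_ua(u)K_j(|u|)^2\le L\sum_ua(u)N_j(|u|).
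\end{equation}
Divide by $V_j$, sum over $j\le t$, and apply Lemma~\ref{lem:compare} to each term on the right:
\[ \frac M{2^n}\sum_ua(u)\Lambda_t(|u|)\le L\sum_ua(u)\Psi_t(|u|)\le\frac{Cn^3L}{V_t}\sum_ua(u)\Lambda_t(|u|). \]
The sum that appears at both ends is at least $\Lambda_t(0)>0$. Cancelling it proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:elias}]
Fix $p<J$. Then $p<2/11$ and $2p-\frac43p^2<\delta$. Take one point of $B_n(p)$ from each class with a given syndrome. These points are at pairwise distance at least $\delta n$. By the Johnson bound for a four-letter alphabet, their number is at most $\delta/(\delta-2p+\frac43p^2)$. Apply Claim~\ref{clm:stab} and Theorem~\ref{thm:hamming}, and let $p$ tend to $J$.
\end{proof}

\section{Proof of Lemma~\ref{lem:compare}}\label{sec:compare}

We bound $K_j(w)$ from below and $N_j(w)$ from above, each by the exponential of an integral in $w$, and then compare the integrands. Put $h(\tau)=(\ln4)H_4(\tau)$. We use the standard estimate
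\begin{equation}\label{eq:vol}
\frac{e^{nh(j/n)}}{n+1}\le V_j\le e^{nh(j/n)} .
\end{equation}

\subsection{The Krawtchouk polynomials}

For $0\le\tau\le2/11$, consider the quadratic
\begin{align*}
\Phi_{\tau,v}(r)&=3(1-v)r^2-(3-2v-4\tau)r+v\\
&=4\tau r-(1-r)\bigl(3r-v(1+3r)\bigr).
\end{align*}
Its roots are real for $0\le v\le\omega(\tau)$, where
\[ \omega(\tau)=\frac34-\frac\tau2-\frac12\sqrt{3\tau(1-\tau)} \]
is a decreasing function of $\tau$. They coincide at $v=\omega(\tau)$. Let $r_\tau(v)$ be the larger root.

The vertex of the quadratic lies in $(0,1]$ and $\Phi_{\tau,v}(1)=4\tau$. So $0<r_\tau(v)\le1$, and $r_\tau(v)<1$ if $\tau>0$. For $r\in[0,1]$, the second expression shows that $\Phi_{\tau,v}(r)$ is nondecreasing in both $\tau$ and $v$. In particular, $r_\tau(v)$ is nonincreasing in $v$. The formula for the product of the roots gives
\begin{equation}\label{eq:product}
r_\tau(v)^2\ge\frac v{3(1-v)} .
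\end{equation}

The next claim is a one-sided version of a familiar estimate for ratios of Krawtchouk values~\cite{MRRW77,KL95}.

\begin{claim}\label{clm:kraw}
Let $\tau=j/n\le2/11$. For every integer $0\le w\le\omega(\tau)n$,
\begin{equation}\label{eq:kraw}
K_j(w)\ge V_j\exp\Bigl(n\int_0^{w/n}\ln r_\tau(v)\,dv\Bigr).
\end{equation}
Moreover, if $\tau>0$ then
\begin{equation}\label{eq:turn}
h(\tau)+2\int_0^{\omega(\tau)}\ln r_\tau(v)\,dv=\ln4-h(\omega(\tau)).
\end{equation}
\end{claim}
\begin{proof}
Summing the definition of $K_j$ over the $3n$ neighbors of a word of weight $i$ gives
\begin{equation}\label{eq:rec}
3(n-i)K_j(i+1)=(3n-4j-2i)K_j(i)-iK_j(i-1).
\end{equation}
Let $\kappa_i=K_j(i+1)/K_j(i)$. We show by induction that $\kappa_i\ge r_\tau(i/n)$ for $i\le\omega(\tau)n$. At $i=0$ both sides equal $1-4\tau/3$. For $i\ge1$, put $v=i/n$. The induction hypothesis and monotonicity give $\kappa_{i-1}\ge r_\tau(v)$, and so
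\[ 3(1-v)\kappa_i\ge3-2v-4\tau-\frac v{r_\tau(v)}=3(1-v)r_\tau(v). \]
Multiplying these ratios, and using again that $r_\tau$ is nonincreasing, proves~\eqref{eq:kraw}.

For~\eqref{eq:turn}, define $x(v)\in(0,1)$ by $r_\tau(v)=(1-x)/(1+3x)$, and let
\[ W(x,v)=(1-v)\ln(1+3x)+v\ln(1-x)-\tau\ln x . \]
Under this substitution, $\Phi_{\tau,v}(r)=0$ becomes $\partial W/\partial x=0$. Hence $\frac d{dv}W(x(v),v)=\ln r_\tau(v)$.

Let $\xi=\sqrt{\tau/(3(1-\tau))}$. Then $x(0)=\xi^2$ and
\[ W(\xi^2,0)=\ln(1+3\xi^2)-2\tau\ln\xi=h(\tau). \]
At the other end, writing $\omega=\omega(\tau)$, we have
\[ \omega=\frac{3(1-\xi)^2}{4(1+3\xi^2)},\qquad1-\omega=\frac{(1+3\xi)^2}{4(1+3\xi^2)} . \]
Since~\eqref{eq:product} is an equality there, $x(\omega)=\xi$. The left side of~\eqref{eq:turn} is thus
\[ 2W(\xi,\omega)-h(\tau)=2(1-\omega)\ln(1+3\xi)+2\omega\ln(1-\xi)-\ln(1+3\xi^2). \]
By the formulas for $\omega$ and $1-\omega$, this equals $\ln4+(1-\omega)\ln(1-\omega)+\omega\ln(\omega/3)$, as required.
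\end{proof}

\subsection{The intersection numbers}

For $0<\tau\le2/11$ and $0\le v<2\tau$, let $\theta_\tau(v)\in(0,1)$ be the solution of
\begin{equation}\label{eq:theta}
(1-v)\frac{3\theta^2}{1+3\theta^2}+v\,\frac{1+2\theta}{2+2\theta}=\tau .
\end{equation}
The left side increases strictly from $v/2$ to $3/4$ as $\theta$ goes from $0$ to $1$. So the solution exists, is unique, and increases with $\tau$. Let
\[ \lambda(\theta)=\frac{2\theta(1+\theta)}{1+3\theta^2}=1-\frac{(1-\theta)^2}{1+3\theta^2}, \]
which increases from $0$ to $1$ on $[0,1]$. For $0\le v<4/11$, put $z(v)=\lambda(\theta_{2/11}(v))$.

\begin{claim}\label{clm:inter}
For all integers $j\le2n/11$ and $w<4n/11$,
\[ N_j(w)\le(n+1)V_j\exp\Bigl(n\int_0^{w/n}\ln z(v)\,dv\Bigr). \]
\end{claim}
\begin{proof}
We may assume $j\ge1$ and $w\le2j$, as the other cases are trivial. Let $\tau=j/n$. For a word $u$ of weight $w$ and any $\theta>0$,
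\begin{equation}\label{eq:gen}
N_j(w)\,\theta^{2j}\le\sum_x\theta^{|x|+|x+u|}=(1+3\theta^2)^n\lambda(\theta)^w .
\end{equation}
Thus $N_j(w)\le\exp(nF(\theta,w/n))$, where
\[ F(\theta,v)=\ln(1+3\theta^2)+v\ln\lambda(\theta)-2\tau\ln\theta . \]
Equation~\eqref{eq:theta} says that $\partial F/\partial\theta=0$. Also $F(\theta_\tau(0),0)=h(\tau)$. For $v<2\tau$ it follows that
\[ F(\theta_\tau(v),v)=h(\tau)+\int_0^v\ln\lambda(\theta_\tau(s))\,ds\le h(\tau)+\int_0^v\ln z(s)\,ds . \]
With~\eqref{eq:vol}, this proves the claim for $w<2j$. For $w=2j$, use $F(\theta_\tau(v),2\tau)\le F(\theta_\tau(v),v)$ and let $v$ increase to $2\tau$.
\end{proof}

\subsection{Comparing the two}

\begin{claim}\label{clm:slope}
If $0\le\tau\le2/11$, $0\le v\le\omega(\tau)$ and $v<4/11$, then $z(v)\le r_\tau(v)^2$.
\end{claim}
\begin{proof}
Write $\theta=\theta_{2/11}(v)$, $z=z(v)$ and $D=11(1-\theta)(1+3\theta)$. Solving~\eqref{eq:theta} for $v$ gives
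\[ v=\frac{2(1+\theta)(2-27\theta^2)}D,\qquad1-v=\frac{(1+3\theta^2)(7+18\theta)}D . \]
In particular $\theta\le\sqrt{2/27}<3/11$.

\smallskip\noindent{\bf Case 1:} $\theta\le2/27$. By these formulas, the inequality $z\le v/(3(1-v))$ is equivalent to $81\theta^2+21\theta-2\le0$. This holds in the present case, and the claim follows from~\eqref{eq:product}.

\smallskip\noindent{\bf Case 2:} $\theta>2/27$. It suffices to show $\Phi_{2/11,v}(\sqrt z)\le0$. Indeed, then $\Phi_{\tau,v}(\sqrt z)\le0$, so $\sqrt z$ is at most the larger root. Substituting, we get
\[ D\cdot\Phi_{2/11,v}(\sqrt z)=2(1+\theta)(2+21\theta+27\theta^2)-(17+42\theta+33\theta^2+108\theta^3)\sqrt z . \]
After squaring, what we need is that
\[ \theta(17+42\theta+33\theta^2+108\theta^3)^2-2(1+\theta)(1+3\theta^2)(2+21\theta+27\theta^2)^2\ge0 . \]
The left side equals $(1-\theta)Y(\theta)$, where
\[ Y(\theta)=-8+105\theta+243\theta^2-765\theta^3-1845\theta^4-3240\theta^5-7290\theta^6 . \]
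The function $Y(\theta)/\theta$ is concave for $\theta>0$, since each of its terms is. Also $Y(1/14)>0.4$ and $Y(3/11)>5$. Hence $Y>0$ on $[1/14,3/11]$, and this interval contains $\theta$.
\end{proof}

\noindent{\bf Lemma~\ref{lem:compare} (restated)}\ \ {\it
There is an absolute constant $C$ such that for all $n\ge100$, $t\le2n/11$ and $0\le w\le n$, we have $V_t\Psi_t(w)\le Cn^3\Lambda_t(w)$.}

\begin{proof}
If $w>2t$ then $\Psi_t(w)=0$. So assume $w\le2t$, and put $\tau=t/n$ and $v=w/n\le4/11$.

\smallskip\noindent{\bf Case 1:} $v\le\omega(\tau)$. Here $v<4/11$, because $\omega(2/11)<4/11$. Claims~\ref{clm:kraw}, \ref{clm:slope} and~\ref{clm:inter}, in that order, give
\[ \Lambda_t(w)\ge\frac{K_t(w)^2}{V_t}\ge V_t\exp\Bigl(2n\int_0^v\ln r_\tau\Bigr)\ge V_t\exp\Bigl(n\int_0^v\ln z\Bigr)\ge\frac{V_t\Psi_t(w)}{(n+1)^2}. \]

\noindent{\bf Case 2:} $v>\omega(\tau)$. Now $K_t(w)$ might vanish, so we use a smaller radius. Let $j<t$ be largest with $\omega(j/n)\ge v$, and put $\sigma=j/n$. Then $\omega(\sigma+1/n)<v\le4/11<\omega(0.15)$, so $\sigma>0.14$. The function $h\circ\omega$ is Lipschitz on $[0.14,2/11]$, and $h$ is increasing on $[0,3/4]$. Therefore $h(\omega(\sigma))\le h(v)+O(1/n)$.

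Using~\eqref{eq:vol}, Claim~\ref{clm:kraw} and $\ln r_\sigma\le0$, we obtain
\[ \Lambda_t(w)\ge\frac{K_j(w)^2}{V_j}\ge\frac1{n+1}\exp\Bigl(nh(\sigma)+2n\int_0^{\omega(\sigma)}\ln r_\sigma\Bigr)=\frac{4^ne^{-nh(\omega(\sigma))}}{n+1}=\Omega\Bigl(\frac{4^n}{n^2V_w}\Bigr). \]
On the other hand, counting all pairs of words of weight $i$ gives $N_i(w)V_w\le V_i^2$. Hence $\Psi_t(w)\le(n+1)V_t/V_w$. Since $2H_4(2/11)=0.972\ldots<1$, we have $V_t^2\le4^n$. Thus $V_t\Psi_t(w)\le(n+1)4^n/V_w=O(n^3)\Lambda_t(w)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:random}}\label{sec:random}

We begin with the two comparisons with erasures. Let $\mu$ be the law of $Z$. Here $\log$ is to base $2$.

\begin{proof}[Proof of Lemma~\ref{lem:erasure}]
{\bf The first inequality.} Shannon entropy is at most R\'enyi entropy of order $1/2$. Apply this inside each coset $c$ of $S$, and then use concavity of the logarithm:
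\[ \mathbf H(Z\mid Z+S)\le\log\sum_c\Bigl(\sum_{x\in c}\sqrt{\mu(x)}\Bigr)^2=\log\sum_{s\in S}\sum_x\sqrt{\mu(x)\mu(x+s)}=\log\sum_{s\in S}\zeta^{|s|}. \]
Write the last sum as $\sum_{s\in S}\prod_i\phi_i(s_i)$. Initially every $\phi_i$ is $(1-\zeta)\delta_0+\zeta\mathbf 1$, where $\delta_0$ is the indicator of $0$ and $\mathbf 1$ is the constant function. One coordinate at a time, replace $\phi_j$ by $\mathbf 1$ with probability $e_1$ and by $\delta_0$ otherwise. At the end the sum is $|S_T|$. So it suffices to show that no step decreases the expected logarithm.

Fix the functions $\phi_i$ for $i\ne j$. For $\alpha\in\Sigma$, let
\[ \nu(\alpha)=\sum_{s\in S:\ s_j=\alpha}\ \prod_{i\ne j}\phi_i(s_i). \]
Each $\phi_i$ is a nonnegative combination of $\delta_0$ and $\mathbf 1$. Hence $\nu$ is a nonnegative combination of functions of the form $\alpha\mapsto\#\{s\in S':s_j=\alpha\}$, with $S'$ a subspace. Each of these is largest at $\alpha=0$. It follows that $x=\sum_{\alpha\ne0}\nu(\alpha)/\nu(0)$ lies in $[0,3]$.

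Before the step, the logarithm is $\log\nu(0)+\log(1+\zeta x)$. After it, the expected logarithm is $\log\nu(0)+e_1\log(1+x)$. The concave function $(1+x)^{e_1}$ agrees with $1+\zeta x$ at $x=0$ and at $x=3$. So it is at least $1+\zeta x$ in between, as required.

\medskip\noindent{\bf The second inequality.} We first show that for every distribution $P$ on a finite set with uniform distribution $U$,
\begin{equation}\label{eq:reverse}
D(\rho P+(1-\rho)U\,\|\,U)\ge e_2\,D(P\,\|\,U).
\end{equation}
Let $\varphi(y)=(1+y)\ln(1+y)-y$. In natural units, $D(P\|U)=\E_U\varphi(P/U-1)$. So it is enough to prove $\varphi(\rho y)\ge e_2\varphi(y)$ for all $y\ge-1$. Note that
\[ e_2=\varphi(-\rho)=\sum_{i\ge2}\frac{\rho^i}{i(i-1)}\le\rho^2 . \]
For $y\ge0$, the formula $\varphi(y)=y^2\int_0^1\frac{1-s}{1+sy}\,ds$ gives $\varphi(\rho y)\ge\rho^2\varphi(y)$. For $y=-s$ with $0<s\le1$, the ratio $\varphi(\rho y)/\varphi(y)$ is the average of the decreasing sequence $(\rho^i)_{i\ge2}$ with weights proportional to $s^i/(i(i-1))$. Increasing $s$ shifts the weights toward larger $i$. The ratio is therefore smallest at $s=1$, where it equals $e_2$. This proves~\eqref{eq:reverse}.

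Each coordinate of $Z$ can be generated by taking $0$ with probability $\rho$ and a uniform letter otherwise. One coordinate at a time, replace it by $0$ with probability $e_2$ and a uniform letter otherwise, and \emph{reveal} which choice was made. We claim that no step decreases the conditional entropy of the syndrome.

Condition on the earlier choices and work in the group $\Sigma^n/S^\perp$. Let $X$ be the image of all coordinates other than $j$. Let $\bar Z_j$ be the image of coordinate $j$, and let $\bar U$ be the image of a uniform letter placed in that coordinate. Then $\bar U$ is uniform on a subgroup $\Gamma$. Applying~\eqref{eq:reverse} to the conditional law of $X$ on each coset of $\Gamma$, and averaging, gives
\[ \mathbf H(X+\bar U)-\mathbf H(X+\bar Z_j)\ge e_2\bigl(\mathbf H(X+\bar U)-\mathbf H(X)\bigr). \]
That is, $\mathbf H(X+\bar Z_j)\le e_2\mathbf H(X)+(1-e_2)\mathbf H(X+\bar U)$, as claimed.

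At the end, the error is zero on a random set $T$ of density $e_2$ and uniform elsewhere. Given $T$, its syndrome is uniform on $(\Sigma^{[n]\setminus T}+S^\perp)/S^\perp$. The dual of $\Sigma^{[n]\setminus T}+S^\perp$ is $S_T$, so this group has order $|S|/|S_T|$. Hence $\mathbf H(Z+S^\perp)\le\log|S|-f_S(e_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
At $p=1/10$ we have $e_1<0.582$ and $e_2>0.598$. As $p$ decreases, $e_1$ decreases and $e_2$ increases. So $f_S(e_1)\le f_S(e_2)$ throughout our range. The class determines the syndrome, and so Lemma~\ref{lem:erasure} gives
\begin{align*}
\mathbf H(Z+S\mid Z+S^\perp)&=\mathbf H(Z)-\mathbf H(Z\mid Z+S)-\mathbf H(Z+S^\perp)\\
&\ge2H_4(p)n-f_S(e_1)-(n-k)+f_S(e_2)\\
&\ge2H_4(p)n-(n-k).
\end{align*}
This is~\eqref{eq:entropy}.

Now suppose that the rate exceeds the hashing bound by at least $\eps$. Let
\[ \iota(Z)=\log\frac{\mu(Z+S^\perp)}{\mu(Z+S)} . \]
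By~\eqref{eq:entropy}, $\E\,\iota(Z)\ge\eps n$. Changing one coordinate of $Z$ changes $\iota$ by at most $2\Delta$, where $\Delta=\log(3(1-p)/p)$. McDiarmid's inequality gives
\[ \Pr[\iota(Z)\le\eps n/2]\le\exp(-\eps^2n/(8\Delta^2)). \]
If $\iota(Z)>\eps n/2$, then the class of $Z$ has probability less than $2^{-\eps n/2}$ given its syndrome. A decoder names one class per syndrome, so such errors contribute at most $2^{-\eps n/2}$ to its success probability. Adding the two bounds completes the proof.
\end{proof}

\section{Larger alphabets}\label{sec:qary}

We describe the changes needed for Theorem~\ref{thm:qmain}. Put $Q=q^2$ and $m=Q-1\ge3$. The operators $P_x$, for $x\in(\F_q^2)^n$, are now the Weyl operators. The sign $(-1)^{[x,u]}$ is replaced by a nontrivial additive character of $\F_q$ evaluated at $[x,u]$. Sums $x+y$ become differences $y-x$ in Claim~\ref{clm:moment} and in the definition of $N_j$, and $V_j=\binom njm^j$. Set
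\[ \rho(\tau)=1-\frac{Q\tau}m,\qquad\zeta(\tau)=2\sqrt{\frac{\tau(1-\tau)}m}+\frac{(m-1)\tau}m . \]

\medskip\noindent{\bf The converse for list decoding.}
Claims~\ref{clm:stab} and~\ref{clm:moment} are unchanged, and~\eqref{eq:sphere} holds with $q^n$ in place of $2^n$. For $0<\tau=t/n\le1/8$ we need only the single radius $j=t$.

In the analogue of~\eqref{eq:gen}, take $\theta^2=\tau/(m(1-\tau))$. This gives $N_t(w)\le(n+1)V_t\,\zeta(\tau)^w$. We have $\zeta(\tau)\le\zeta(1/8)<0.49$ for every $q$.

The recurrence~\eqref{eq:rec} becomes
\[ m(n-i)K_t(i+1)=(mn-Qt-(m-1)i)K_t(i)-iK_t(i-1). \]
We show by induction that $K_t(i+1)/K_t(i)\ge0.7$ for $v=i/n\le1/4$. For this it is enough that
\[ m-Q\tau-(m-1)v-\frac v{0.7}-0.7\,m(1-v)\ge0 . \]
The left side is smallest at $\tau=1/8$ and $v=1/4$, where it equals $m/10-13/56>0$.

Thus for $w\le2t$ we have $K_t(w)^2\ge0.49^wV_t^2\ge V_tN_t(w)/(n+1)$. For $w>2t$ we have $N_t(w)=0$. Substituting in~\eqref{eq:sphere} yields
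\[ M\cdot V_t\le(n+1)\cdot L\cdot q^n, \]
and part (b) follows as before.

\medskip\noindent{\bf Random stabilizer codes.}
Take $S$ uniform among the $\F_q$-subspaces $S\subseteq S^\perp$ of dimension $n-k$. Claim~\ref{clm:witt} holds with $q$ in place of the base $2$. An $\F_q$-span lies inside the $\F_Q$-span, so Theorem~\ref{thm:ghk} applies, and the proof of part (a) goes through.

\medskip\noindent{\bf Random errors.}
The proof of Lemma~\ref{lem:erasure} applies to any additive subgroup $S$. It gives $e_1=\log_Q(1+m\zeta(p))$, because $x$ now ranges over $[0,m]$, and $e_2=\rho(p)+(1-\rho(p))\ln(1-\rho(p))$. As $p\to0$ we have $e_1\to0$ and $e_2\to1$. So $e_1\le e_2$ for all $p$ up to some $p_q>0$, and the proof of Theorem~\ref{thm:random} applies in that range. \qed

\end{document}
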